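\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\newtheorem*{rem*}{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\fhi}{\varphi}
\newcommand{\inv}{^{-1}}
\newcommand{\bnd}{\partial}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Cr}{\mathrm{C}^*_{\mathrm r}}
\newcommand{\cont}{\mathrm{C}}
\newcommand{\Cc}{\mathrm{C}_{\mathrm c}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Type I groups have a cocompact amenable subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

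\begin{document}

\begin{abstract}
A locally compact group $G$ has a cocompact amenable subgroup $P$ as soon as its reduced Hecke C*-algebra with respect to some compact subgroup $K$ is of type~I. If the irreducible representations of this algebra have dimension at most $n$, then $G$ is a union of at most $n$ double cosets $KgP$. The case $n=1$ is Monod's Iwasawa decomposition for Gelfand pairs.

Taking $K$ trivial proves the type~I conjecture of Caprace, Kalantar and Monod. We also show that the quasi-regular representation on a homogeneous Furstenberg boundary is always irreducible.
\end{abstract}
\maketitle

Let $G$ be a locally compact group; no countability assumption is made. Subgroups are closed, and representations are continuous and unitary. A representation is \textbf{tempered} if it is weakly contained in the left regular representation $\lambda$, that is, if it factors through the reduced C*-algebra $\Cr(G)$. The Haar probability measure $\kappa$ of a compact subgroup $K<G$ is a projection in the multiplier algebra of $\Cr(G)$.

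\begin{defi*}
We call $(G,K)$ a \textbf{type~I pair} if the reduced Hecke algebra $\kappa\,\Cr(G)\,\kappa$ is a C*-algebra of type~I.
\end{defi*}

The irreducible representations of this algebra are the non-zero spaces $\pi^K$ of $K$-fixed vectors in the irreducible tempered representations $\pi$ of $G$. So the condition holds whenever all these spaces are finite-dimensional. It holds in particular for Gelfand pairs, where the algebra is commutative and $\dim\pi^K\leq 1$. It also holds for every $K$ if $G$ is a group of type~I.

Monod~\cite{Mon20} proved that every Gelfand pair has an Iwasawa decomposition $G=KP$ with $P$ amenable, and he has recently obtained finer results under the same hypothesis~\cite{Mon26}. For second countable groups, Wendt and Yamashita~\cite{WY} gave another proof and characterised the existence of such a decomposition by a Liouville property. Commutativity enters~\cite{Mon20} through the Markov--Kakutani theorem and~\cite{WY} through a Choquet--Deny argument. We show that it can be replaced by the type~I condition.

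Write $\bnd G$ for the Furstenberg boundary of $G$, its universal minimal strongly proximal compact space~\cite{Gla}, and $\lambda_{G/P}$ for the quasi-regular representation on $L^2(G/P)$.

\begin{thm*}
Let $(G,K)$ be a type~I pair. Then $G$ has a cocompact amenable subgroup $P$ such that $\bnd G=G/P$ and $\lambda_{G/P}$ is irreducible.

If $\dim\pi^K\leq n$ for every irreducible tempered representation $\pi$, then
\[
G=Kg_1P\cup\dots\cup Kg_nP\qquad\text{for some } g_1,\dots,g_n\in G.
\]
\end{thm*}

For $n=1$ we get $G=KP$, which is the theorem of~\cite{Mon20}. At the other extreme, $K$ may be trivial:

\begin{cor}\label{cor:conj}
Every locally compact group of type~I has a cocompact amenable subgroup. It is enough that $\Cr(G)$ be of type~I.
\end{cor}

For second countable groups, the first sentence is Conjecture~A of Caprace, Kalantar and Monod~\cite{CKM}. They proved it for hyperbolic groups that admit a uniform lattice, and for groups acting minimally on locally finite trees, following earlier work on trees by Nebbia~\cite{Neb} and Houdayer--Raum~\cite{HR}. Houdayer and Morando~\cite{HM} have since characterised the type~I groups among the non-amenable closed groups acting minimally on such trees. To our knowledge, the conjecture was open in general even for CCR groups.

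Two consequences can be read off at once. Groups of type~I are exact, by~\cite[\S7.1]{KW}. Moreover, the description in~\cite[Thm.~D]{CCMT} of non-amenable hyperbolic groups with a cocompact amenable subgroup applies to all non-amenable hyperbolic groups of type~I, whether or not they are known to contain a lattice. There is also an analogue of the classification of non-positively curved Gelfand pairs given in~\cite{Mon20}:

\begin{cor}\label{cor:cat}
Let $(G,K)$ be a type~I pair. Suppose that $G$ acts continuously and cocompactly by isometries on a geodesically complete locally compact {\upshape CAT(0)} space $X$, with no fixed point at infinity.

Then $X$ is a product of flats, symmetric spaces of non-compact type, Bruhat--Tits buildings and biregular trees.
\end{cor}

The converse of Corollary~\ref{cor:conj} fails, since many amenable groups are not of type~I. However, the proof uses only a small part of the dual of $G$, and on that part the condition is both necessary and sufficient. For a vector $v$ in a representation $\pi$, put $\fhi_v(g)=\ip{\pi(g)v}{v}$. We call $\pi$ \textbf{positive} if $\fhi_v\geq 0$ for some $v\neq 0$. All quasi-regular representations are positive.

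\begin{cor}\label{cor:iff}
A locally compact group $G$ has a cocompact amenable subgroup if and only if it has a positive tempered representation $\pi$ such that $\pi(\Cs(G))$ is of type~I.

In that case $\bnd G=G/P$ is homogeneous, and $\lambda_{G/P}$ is irreducible and weakly contained in every positive tempered representation.
\end{cor}

For semi-simple Lie groups this irreducibility is classical~\cite{Kos}. The count of double cosets in the Theorem likewise comes from an exact formula, which holds for all pairs.

\begin{cor}\label{cor:count}
Let $K$ be any compact subgroup of a locally compact group $G$. Then, in $\NN\cup\{\infty\}$,
\[
|K\backslash\bnd G|=\min\big\{\dim\pi^K : \pi\text{ is positive and tempered}\big\}.
\]
In particular, $G=KP$ for some amenable $P<G$ if and only if some positive tempered representation has a one-dimensional space of $K$-fixed vectors.
\end{cor}

\begin{rem*}
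The proof constructs, on any $G$, a substitute for Harish-Chandra's function $\Xi$: a pure tempered positive definite function that is maximal for the pointwise order. If the associated representation contains a compact operator, we show that its Hilbert space is a vector lattice. The homogeneous space $G/P$ is then recovered from the order structure.

Several ingredients are borrowed. Inequality~\eqref{eq:herz} below is Herz's majorisation principle~\cite{Herz}. The Lemma refines the known fact that a positive representation dominates $\lambda$ in norm on positive functions, see~\cite{Sha}. Its proof combines the variational method for scaling non-negative matrices~\cite{MO} with the ground state transform of potential theory. Averages of translates of a positive vector are used to study boundary representations by Bader and Muchnik~\cite{BM}, and the idea of testing the type~I condition on boundary representations is from~\cite{CKM}. Finally, we use the following result of Monod, the Proposition in~\cite{Mon20}: \emph{if $\bnd G=G/P$, then $P$ is amenable}.
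\end{rem*}

\medskip
\emph{Proof of the Theorem and of Corollary~\ref{cor:conj}.}
We use two standard facts. The image of an irreducible representation of a type~I C*-algebra contains a non-zero compact operator (Glimm~\cite{Gli}, and Sakai~\cite{Sak} in the non-separable case). An irreducible C*-algebra of operators that contains one non-zero compact operator contains all of them~\cite[4.1.10]{Dix}. The main work is in the following statement.

\begin{prop*}
Let $G$ be a locally compact group.
\begin{enumerate}[\upshape(i)]
\item There is an irreducible positive tempered representation $\sigma$ of $G$ that is weakly contained in every positive tempered representation.
\item If $\sigma(\Cs(G))$ contains a non-zero compact operator, then $\bnd G=G/P$ for a cocompact amenable subgroup $P$, and $\sigma\cong\lambda_{G/P}$.
\end{enumerate}
\end{prop*}

Assume this for now. Let $\xi$ be a unit vector of $\sigma$ with $\fhi_\xi\geq 0$. Then $\ip{\sigma(\kappa)\xi}{\xi}=\int_K\fhi_\xi\,d\kappa>0$, so $\sigma^K\neq 0$. The Hecke algebra acts irreducibly on $\sigma^K$ and vanishes on its orthogonal complement. If this algebra is of type~I, then $\sigma(\Cs(G))$ therefore contains a non-zero compact operator, and (ii) gives the first assertion of the Theorem.

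Next, realise $\lambda_{G/P}$ using a quasi-invariant measure on $G/P$ that is $K$-invariant. This measure has full support, so $\cont(K\backslash G/P)$ embeds as a dense subspace of $L^2(G/P)^K$. Hence
\begin{equation}\label{eq:count}
|K\backslash G/P|=\dim(\lambda_{G/P})^K\quad\text{in }\NN\cup\{\infty\}.
\end{equation}
Since $\lambda_{G/P}\cong\sigma$ is irreducible and tempered, the second assertion follows. Corollary~\ref{cor:conj} is the case $K=\{e\}$, because $\Cr(G)$ is a quotient of $\Cs(G)$.\qed

\medskip
We now prepare the proof of the Proposition. Fix a left Haar measure $dg$. For a representation $\pi$, let $\sS(\pi)$ be the set of continuous positive definite functions $\fhi$ with $\fhi(e)\leq 1$ that vanish on $\ker\pi$ when viewed as functionals on $\Cs(G)$. This is a weak* compact convex set. Its non-zero extreme points are the pure states that vanish on $\ker\pi$. Pointwise inequalities between real elements of $\sS(\pi)$ pass to weak* limits, since they can be tested against non-negative functions in $\Cc(G)$. For functions with $\fhi(e)=1$, weak* convergence is the same as uniform convergence on compact sets, by Raikov's theorem~\cite[13.5.2]{Dix}.

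Let $\sF$ be the set of non-negative $f\in\Cc(G)$ with $\|f\|_2=1$, viewed as vectors of $\lambda$. Any $\fhi\in\sS(\lambda)$ with $\fhi(e)=1$ is a limit, uniformly on compact sets, of convex combinations $\sum t_j\fhi_{h_j}$ with unit vectors $h_j\in\Cc(G)$; see~\cite[3.4.1]{Dix}. The function $f=(\sum t_j|h_j|^2)^{1/2}$ lies in $\sF$, and the Cauchy--Schwarz inequality gives $\fhi_f\geq|\sum t_j\fhi_{h_j}|$. Passing to a subnet, and rescaling if $\fhi(e)<1$, we obtain for every $\fhi\in\sS(\lambda)$ a net $(f_i)$ in $\sF$ such that
\begin{equation}\label{eq:herz}
\fhi_{f_i}\longrightarrow\psi\in\sS(\lambda)\quad\text{weak*},\qquad\text{with }\psi\geq|\fhi|.
\end{equation}

The next lemma transfers each $f\in\sF$ into an arbitrary positive representation.

\begin{lem*}
Let $\xi$ be a unit vector in a representation $\pi$ with $\fhi_\xi\geq0$, and let $C$ be the closed convex cone generated by $\pi(G)\xi$. Let $f\in\sF$ have support $D$. There is a unit vector $\eta\in C$ such that $\theta(g)=\ip{\pi(g)\xi}{\eta}$ is strictly positive on $D$ and
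\begin{equation}\label{eq:scale}
\eta=\int_D\frac{f(g)^2}{\theta(g)}\,\pi(g)\xi\,dg .
\end{equation}
This vector satisfies $\fhi_\eta\geq\fhi_f$. Moreover, for every Borel function $u\colon G\to[0,1]$ there is $w\in C$ with $\|w\|\leq1$ and
\begin{equation}\label{eq:error}
\big|\ip{w}{\pi(s)\eta}-\ip{uf}{\lambda(s)f}\big|^2\leq 2\big(\fhi_\eta(s)-\fhi_f(s)\big)\qquad\forall s\in G.
\end{equation}
\end{lem*}

\begin{proof}
Inner products of elements of $C$ are real and non-negative. For $v\in C$, put $\theta_v(g)=\ip{\pi(g)\xi}{v}\geq0$ and
\[
J(v)=\int_D f^2\log\theta_v\,dg-\tfrac12\|v\|^2\ \in[-\infty,\infty).
\]
A suitable finite sum $v$ of translates of $\xi$ has $\theta_v>0$ on $D$, so $J$ is not identically $-\infty$. Since $J(v)\leq\log\|v\|-\frac12\|v\|^2$, the sets $\{J\geq c\}$ are bounded. The set $\pi(D)\xi$ is norm compact, so if a bounded net converges weakly in $C$, the corresponding functions $\theta_v$ converge uniformly on $D$. Thus $v\mapsto\int f^2\log(\theta_v+\epsilon)$ is weakly continuous on bounded sets for each $\epsilon>0$. Taking the infimum over $\epsilon$ shows that $J$ is weakly upper semi-continuous on bounded sets. Therefore $J$ attains its maximum at some $\eta\in C$.

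Write $\theta=\theta_\eta$; it is positive almost everywhere for the measure $f^2dg$. Maximality of $J(t\eta)$ at $t=1$ gives $\|\eta\|=1$. For $v\in C$ and $t>0$, the inequality $J(\eta+tv)\leq J(\eta)$ reads
\[
\int_D f^2\,\frac1t\log\Big(1+t\frac{\theta_v}{\theta}\Big)\,dg\leq\ip{\eta}{v}+\frac t2\|v\|^2 .
\]
Letting $t\to0$, Fatou's lemma gives
\begin{equation}\label{eq:first}
\int_D f^2\,\frac{\theta_v}{\theta}\,dg\leq\ip{\eta}{v}\qquad\forall v\in C.
\end{equation}
Take $v=\pi(s)\xi$ with $s\in D$. Since $\theta\leq1$ and $\theta_v(s)=1$, we get $\theta(s)\geq\int f^2\theta_v>0$. So the right-hand side of~\eqref{eq:scale} is a well-defined vector $\eta'\in C$, and $\ip{\eta'}{\eta}=\int f^2=1$. Applying~\eqref{eq:first} to $v=\eta'$ gives $\|\eta'\|^2\leq1$. Hence $\eta'=\eta$, which is~\eqref{eq:scale}.

Now fix $s\in G$ and define
\[
\alpha(g)=f(g)\sqrt{\frac{\theta(s\inv g)}{\theta(g)}},\qquad
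\beta(g)=f(s\inv g)\sqrt{\frac{\theta(g)}{\theta(s\inv g)}},
\]
where each expression is zero when its first factor vanishes. By~\eqref{eq:scale} we have $\|\alpha\|_2^2=\ip{\eta}{\pi(s)\eta}$. By~\eqref{eq:scale} and the left invariance of $dg$ we have $\|\beta\|_2^2=\ip{\pi(s)\eta}{\eta}$. Both numbers equal $\fhi_\eta(s)$, which is real. As $\alpha\beta=f\cdot\lambda(s)f$, it follows that
\[
\|\alpha-\beta\|_2^2=2\big(\fhi_\eta(s)-\fhi_f(s)\big).
\]
In particular $\fhi_\eta\geq\fhi_f$.

Finally, given $u$, set $w=\int_D u f^2\theta\inv\,\pi(g)\xi\,dg$. Both $w$ and $\eta-w$ lie in $C$, so $\|w\|^2\leq\ip{w}{\eta}\leq\|w\|$. Moreover
\[
\ip{w}{\pi(s)\eta}-\ip{uf}{\lambda(s)f}=\int_G u\,\alpha\,(\alpha-\beta)\,dg .
\]
Since $\|\alpha\|_2\leq1$, the Cauchy--Schwarz inequality gives~\eqref{eq:error}.
\end{proof}

\begin{proof}[Proof of part \textup{(i)} of the Proposition]
Consider the non-empty closed faces $Z$ of $\sS(\lambda)$ with the following property: if $\fhi\in Z$ and $\psi\in\sS(\lambda)$ satisfy $\re\psi\geq\re\fhi$, then $\psi\in Z$. By compactness and Zorn's lemma, there is a minimal such face $Z$. For a non-negative $h\in\Cc(G)$, the subset of $Z$ on which $\re\int h\fhi$ is maximal is a face of the same kind, so it is all of $Z$. Thus all elements of $Z$ have the same real part, which we call $\Xi$.

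Let $\fhi\in Z$ and choose $\psi\geq|\fhi|$ as in~\eqref{eq:herz}. Then $\psi\in Z$, so $\Xi=\psi\geq|\fhi|\geq\re\fhi=\Xi$. Hence $\fhi=\Xi\geq0$. We have shown that $Z=\{\Xi\}$. Therefore $\Xi$ is an extreme point of $\sS(\lambda)$, and
\begin{equation}\label{eq:max}
\psi\in\sS(\lambda),\ \ \psi\geq\Xi\quad\Longrightarrow\quad\psi=\Xi .
\end{equation}
In particular $\Xi\neq0$, because $\fhi_f\geq0$ for $f\in\sF$. So $\Xi$ is a pure state. Its GNS representation $\sigma$, on a Hilbert space $H$ with cyclic unit vector $\xi$, is irreducible, positive and tempered. By~\eqref{eq:herz} and~\eqref{eq:max}, there is a net $(f_i)$ in $\sF$ with $\fhi_{f_i}\to\Xi$. We fix this net for the rest of the proof.

Let $\pi$ be any positive tempered representation. The Lemma provides unit vectors $\eta_i$ of $\pi$ with $\fhi_{\eta_i}\geq\fhi_{f_i}$. Every cluster point of $(\fhi_{\eta_i})$ lies in $\sS(\pi)\subseteq\sS(\lambda)$ and dominates $\Xi$. By~\eqref{eq:max}, we conclude that
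\begin{equation}\label{eq:conv}
\fhi_{\eta_i}\longrightarrow\Xi .
\end{equation}
Hence $\Xi\in\sS(\pi)$, which means that $\sigma$ is weakly contained in $\pi$.
\end{proof}

\begin{proof}[Proof of part \textup{(ii)} of the Proposition]
By assumption, $\sigma(\Cs(G))$ contains all compact operators on $H$. Let $C$ be the closed convex cone generated by $\sigma(G)\xi$, and let $H_\RR$ be its closed real linear span. Since $\Xi$ is real, $H$ is the complexification of the real Hilbert space $H_\RR$.

\smallskip
\emph{Step 1: $H_\RR$ is a vector lattice.}
Let $\eta_i\in C$ be given by the Lemma for $\sigma$, $\xi$ and $f_i$. The orthogonal projection onto the line through $\xi$ belongs to $\sigma(\Cs(G))$. Evaluating~\eqref{eq:conv} on it gives $|\ip{\eta_i}{\xi}|^2\to1$. As $\ip{\eta_i}{\xi}\geq0$, we obtain
\begin{equation}\label{eq:norm}
\|\eta_i-\xi\|\longrightarrow0 .
\end{equation}

Choose an ultrafilter $\omega$ on the index set that contains all tails, and let $L$ be the corresponding ultrapower of the real space $L^2(G)$. Its elements are represented by bounded families $(x_i)$, and $\ip{x}{y}=\lim_\omega\ip{x_i}{y_i}$. With the coordinatewise lattice operations, $L$ is a Hilbert space and a Banach lattice, in which disjoint elements are orthogonal. The group $G$ acts on $L$ through $\lambda$ by isometric lattice automorphisms; we do not need this action to be continuous. Since $\fhi_{f_i}\to\Xi$ pointwise, the formula
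\[
V\sigma(s)\xi=\big(\lambda(s)f_i\big)_i
\]
defines an equivariant linear isometry $V\colon H_\RR\to L$. It maps $C$ into the positive cone $L_+$, and its adjoint $V^*$ is also equivariant.

We claim that $V^*x\in C$ whenever $0\leq x\leq V\xi$. Replacing $x_i$ by $\min(x_i^+,f_i)$, we can write $x=(u_if_i)$ with Borel functions $u_i\colon G\to[0,1]$. Let $w_i\in C$ be the vectors given by the Lemma for $u_i$, and let $w\in C$ be their weak limit along $\omega$. For each $s\in G$, both $\fhi_{\eta_i}(s)$ and $\fhi_{f_i}(s)$ tend to $\Xi(s)$. So~\eqref{eq:error} and~\eqref{eq:norm} give
\[
\ip{w}{\sigma(s)\xi}=\lim_\omega\ip{w_i}{\sigma(s)\eta_i}=\lim_\omega\ip{u_if_i}{\lambda(s)f_i}=\ip{x}{V\sigma(s)\xi}.
\]
Thus $V^*x=w$, proving the claim.

Let $C_0$ be the set of finite non-negative combinations of the vectors $\sigma(s)\xi$. By equivariance and the Riesz decomposition property of $L$, the claim extends to all $x$ such that $0\leq x\leq Vc$ for some $c\in C_0$. Let $E=VV^*$ be the orthogonal projection onto $VH_\RR$, and consider $x=V(c-c')$ with $c,c'\in C_0$. We have $x^+\leq Vc$ and $x^-\leq Vc'$, so $Ex^+$ and $Ex^-$ are in $L_+$. Therefore
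\[
|x|=|Ex^+-Ex^-|\leq Ex^++Ex^-=E|x| .
\]
It follows that $\|E|x|\|\geq\||x|\|$, and hence $E|x|=|x|$. Such elements $x$ are dense in $VH_\RR$, so $VH_\RR$ is a closed sublattice of $L$.

The projection $E$ now preserves $L_+$. Indeed, for $x\geq0$ the element $(Ex)^+$ of $VH_\RR$ is at least as close to $x$ as $Ex$ is, so the two coincide. We give $H_\RR$ the lattice structure with positive cone $H_+=V\inv(L_+)$. This cone is $\sigma(G)$-invariant, and both $V$ and $V^*$ preserve the order.

\smallskip
\emph{Step 2: a compact model.}
A Banach lattice in which $\|x+y\|^2=\|x\|^2+\|y\|^2$ for all disjoint $x,y$ is order isometric to $L^2(\Omega)$, for a disjoint union $\Omega$ of finite measure spaces~\cite[Thm.~1.b.2]{LT}. We identify $H$ with $L^2(\Omega)$ in this way. The algebra $M=L^\infty(\Omega)$ is then maximal abelian on $H$.

A bounded operator $T$ on $H_\RR$ belongs to $M$ if and only if there is $r>0$ with
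\begin{equation}\label{eq:centre}
-rv\leq Tv\leq rv\qquad\forall v\in H_+ .
\end{equation}
Indeed, an operator satisfying~\eqref{eq:centre} preserves $L^2(A)$ for every measurable $A\subseteq\Omega$, so it commutes with all projections of $M$. The converse is clear. Since~\eqref{eq:centre} refers only to the order, $G$ acts on $M$ by $g\cdot T=\sigma(g)T\sigma(g)\inv$.

The elements of $M$ with norm continuous orbit map form a unital C*-subalgebra. It is weakly dense in $M$, because it contains $\int h(g)\,g\cdot T\,dg$ for all $T\in M$ and $h\in\Cc(G)$. By Gelfand duality, this subalgebra is $\cont(Y)$ for a compact space $Y$ with a jointly continuous $G$-action.

\smallskip
\emph{Step 3: $Y$ is homogeneous.}
Fix a compact identity neighbourhood $U\subseteq G$ and some $f\in\sF$ supported in $U$. Suppose that for every $n$ there are $y_1,\dots,y_n\in Y$ such that the sets $Uy_j$ are pairwise disjoint. By compactness of $U$, there are open neighbourhoods $O_j$ of $y_j$ such that the sets $UO_j$ are still pairwise disjoint. Choose non-zero $t_j\geq0$ in $\cont(Y)$ supported in $O_j$. Since $H_+$ spans $H$, there is a unit vector $v_j\in t_jH_+\subseteq H_+$. For $g,g'\in U$ and $j\neq k$ we have $(g\cdot t_j)(g'\cdot t_k)=0$, and hence $\sigma(g)v_j\perp\sigma(g')v_k$.

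Each $\fhi_{v_j}$ is non-negative, so we can apply the Lemma to $v_j$ and $f$. It gives unit vectors $\zeta_j$ with $\fhi_{\zeta_j}\geq\fhi_f$. By~\eqref{eq:scale}, the vector $\zeta_j$ lies in the closed span of $\sigma(U)v_j$, so $\zeta_1,\dots,\zeta_n$ are orthonormal. Let $\psi$ be a weak* cluster point, as $n\to\infty$, of the states
\[
\psi_n=\frac1n\sum_{j=1}^n\fhi_{\zeta_j}\in\sS(\sigma).
\]
Then $\psi\geq\fhi_f$, so the GNS representation $\pi$ of $\psi$ is positive and tempered.

If $a\in\Cs(G)$ and $\sigma(a)$ has rank $r<\infty$, then orthonormality gives $|\psi_n(a)|\leq r\|a\|/n$. By approximation, $\psi$ vanishes on the ideal $I$ of all $a$ such that $\sigma(a)$ is compact. Hence $\pi(I)=0$. But $\sigma(I)\neq0$, and $\sigma$ is weakly contained in $\pi$ by part~(i). This is a contradiction.

There is therefore a finite family $y_1,\dots,y_n$ that is maximal among those with pairwise disjoint sets $Uy_j$. By maximality,
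\begin{equation}\label{eq:cover}
Y=U\inv Uy_1\cup\dots\cup U\inv Uy_n .
\end{equation}
So $G$ has finitely many orbits in $Y$. Each of them is a union of some of the compact sets in~\eqref{eq:cover}, and is thus closed and open. The indicator function of an orbit is a projection commuting with $\sigma(G)$, so irreducibility leaves only one orbit. Let $Q$ be the stabiliser of $y_1$. By~\eqref{eq:cover}, the subgroup $Q$ is cocompact, and consequently $Y\cong G/Q$.

\smallskip
\emph{Step 4: the Furstenberg boundary.}
Fix $b\in\bnd G$. For a real function $t\in\cont(\bnd G)$, let $m_t$ be the operator on $L$ given by coordinatewise multiplication by $g\mapsto t(gb)$, and put $\Phi(t)=V^*m_tV$. As $V$ and $V^*$ preserve the order, $\Phi(t)$ satisfies~\eqref{eq:centre} with any $r>\|t\|_\infty$. Thus $\Phi(t)\in M$. The map $\Phi$ is linear, unital, positive, contractive and equivariant. The last two properties show that it takes its values in $\cont(Y)$.

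The functional $t\mapsto\Phi(t)(y_1)$ is then a $Q$-invariant probability measure on $\bnd G$. Its $G$-orbit is compact because $Q$ is cocompact. By strong proximality this orbit contains a Dirac mass, so the measure is itself a Dirac mass. Hence $Q$ fixes a point of $\bnd G$; let $P\supseteq Q$ be the stabiliser of that point. Then $P$ is cocompact, and minimality gives $\bnd G=G/P$. By the result of~\cite{Mon20} quoted above, $P$ is amenable.

\smallskip
\emph{Step 5: identification of $\sigma$.}
Let $m$ be a quasi-invariant Radon probability measure on $Y=G/Q$. For $v\in H$, let $\nu_v$ be the measure $t\mapsto\ip{tv}{v}$ on $Y$. The map $g\mapsto g\nu_v=\nu_{\sigma(g)v}$ is norm continuous. So $\nu_v$ is a norm limit of convolutions $h*\nu_v$ with $h\in\Cc(G)$, and these are absolutely continuous with respect to $m$. Therefore $\nu_v=p_v\,m$ for some $p_v\in L^1(Y,m)$. It follows that the inclusion $\cont(Y)\subseteq M$ extends to a normal $*$-homomorphism $\rho\colon L^\infty(Y,m)\to M$. By weak density, $\rho$ is onto.

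Given $v,w\in H_+$, put $z=v+w$. We can write $v=\rho(t)z$ and $w=\rho(t')z$ with $t,t'\geq0$ in $L^\infty(Y,m)$. Then $p_v=t^2p_z$ and $p_w=t'^2p_z$, so that
\[
\ip{v}{w}=\int_Y t\,t'\,p_z\,dm=\int_Y\sqrt{p_v}\,\sqrt{p_w}\,dm .
\]
Thus the map $v\mapsto\sqrt{p_v}$ on $H_+$ extends to a linear isometry $H\to L^2(Y,m)$. This isometry is $\cont(Y)$-linear and intertwines $\sigma$ with $\lambda_{G/Q}$. Its range is a non-zero closed $G$-invariant $\cont(Y)$-submodule, which is all of $L^2(Y,m)$ by ergodicity. So $\sigma\cong\lambda_{G/Q}$.

Finally, $P$ is amenable and $P/Q$ is compact, so $P/Q$ carries a $P$-invariant probability measure. Hence $\lambda_{P/Q}$ contains the trivial representation of $P$. By induction in stages, $\lambda_{G/P}$ is a subrepresentation of $\lambda_{G/Q}\cong\sigma$. Since $\sigma$ is irreducible, $\sigma\cong\lambda_{G/P}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cat}]
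The amenable group $P$ given by the Theorem is cocompact in $G$, so it acts cocompactly on $X$. The full isometry group of $X$ fixes no point at infinity, since $G$ does not. By the theorem of Caprace and Monod~\cite[Thm.~B]{CM}, a geodesically complete locally compact CAT(0) space with these two properties is a product as stated.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
Let $R<G$ be cocompact and amenable. Then $\pi=\lambda_{G/R}$ is positive, and it is tempered because induction preserves weak containment. For $h\in\Cc(G)$, the operator $\pi(h)$ has a continuous kernel on the compact space $G/R$. Hence $\pi(\Cs(G))$ consists of compact operators and is of type~I.

Conversely, let $\pi$ be positive and tempered with $\pi(\Cs(G))$ of type~I. By part~(i) of the Proposition, $\sigma$ is an irreducible representation of this algebra, so its image contains a non-zero compact operator. Part~(ii) now gives the subgroup $P$ and the isomorphism $\sigma\cong\lambda_{G/P}$, which proves the remaining assertions.
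\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Let $\pi$ be positive and tempered with $\dim\pi^K=n<\infty$, and put $B=\kappa\,\Cr(G)\,\kappa$. By part~(i) of the Proposition, $\sigma(B)$ is a quotient of $\pi(B)$, so it has dimension at most $n^2$. It acts irreducibly on $\sigma^K$, and hence $\dim\sigma^K\leq n$. The minimum in the statement is therefore $\dim\sigma^K$, which we have seen to be non-zero.

By~\eqref{eq:count}, it remains to show that $\bnd G=G/P$ and $\sigma\cong\lambda_{G/P}$ as soon as one side of the formula is finite. If $\dim\sigma^K<\infty$, then $\sigma(B)$ consists of finite rank operators and part~(ii) applies. If $K$ has finitely many orbits in $\bnd G$, then all $G$-orbits are compact, and $G$ is transitive by minimality. It is covered by finitely many double cosets of $K$ and a point stabiliser, so this stabiliser is cocompact, and it is amenable by~\cite{Mon20}. The proof of Corollary~\ref{cor:iff} then identifies $\sigma$ with the quasi-regular representation on $\bnd G$.

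For the last assertion, a decomposition $G=KP$ with $P$ amenable provides the representation $\lambda_{G/P}$, whose $K$-fixed vectors form a line by~\eqref{eq:count}. Conversely, if the minimum is $1$, then $K$ is transitive on $\bnd G=G/P$, which means that $G=KP$.
\end{proof}

\begin{rem*}
Part~(i) of the Proposition determines $\sigma$ up to weak equivalence, so $\ker\sigma$ is a canonical primitive ideal of $\Cr(G)$. For amenable groups, $\Xi=1$ and $\sigma$ is trivial. If $G$ has no cocompact amenable subgroup, then $\sigma$ is an irreducible representation whose C*-algebra contains no non-zero compact operator. We do not know whether $\sigma(\Cs(G))$ is always simple. In particular, we do not prove the simplicity statement that is proposed in~\cite{CKM} as a route to the conjecture.
\end{rem*}

\begin{thebibliography}{99}

\bibitem{BM} U.~Bader and R.~Muchnik. Boundary unitary representations---irreducibility and rigidity. \emph{J. Mod. Dyn.}, 5:49--69, 2011.

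\bibitem{CCMT} P.-E. Caprace, Y.~Cornulier, N.~Monod and R.~Tessera. Amenable hyperbolic groups. \emph{J. Eur. Math. Soc.}, 17:2903--2947, 2015.

\bibitem{CKM} P.-E. Caprace, M.~Kalantar and N.~Monod. A type~I conjecture and boundary representations of hyperbolic groups. \emph{Proc. Lond. Math. Soc.}, 127, 2023. arXiv:2110.00190.

\bibitem{CM} P.-E. Caprace and N.~Monod. An indiscrete Bieberbach theorem: from amenable CAT(0) groups to Tits buildings. \emph{J. \'Ec. polytech. Math.}, 2:333--383, 2015.

\bibitem{Dix} J.~Dixmier. \emph{C*-algebras}. North-Holland, 1977.

\bibitem{Gla} S.~Glasner. \emph{Proximal flows}. Lecture Notes in Math. 517, Springer, 1976.

\bibitem{Gli} J.~Glimm. Type~I C*-algebras. \emph{Ann. of Math.}, 73:572--612, 1961.

\bibitem{Herz} C.~Herz. Sur le ph\'enom\`ene de Kunze--Stein. \emph{C. R. Acad. Sci. Paris S\'er. A}, 271:491--493, 1970.

\bibitem{HM} C.~Houdayer and B.~Morando. The type~I conjecture for locally compact groups acting on trees. arXiv:2611.34793, 2026.

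\bibitem{HR} C.~Houdayer and S.~Raum. Locally compact groups acting on trees, the type~I conjecture and non-amenable von Neumann algebras. \emph{Comment. Math. Helv.}, 94:185--219, 2019.

\bibitem{KW} E.~Kirchberg and S.~Wassermann. Permanence properties of C*-exact groups. \emph{Doc. Math.}, 4:513--558, 1999.

\bibitem{Kos} B.~Kostant. On the existence and irreducibility of certain series of representations. \emph{Bull. Amer. Math. Soc.}, 75:627--642, 1969.

\bibitem{LT} J.~Lindenstrauss and L.~Tzafriri. \emph{Classical Banach spaces II}. Springer, 1979.

\bibitem{MO} A.~W. Marshall and I.~Olkin. Scaling of matrices to achieve specified row and column sums. \emph{Numer. Math.}, 12:83--90, 1968.

\bibitem{Mon20} N.~Monod. Gelfand pairs admit an Iwasawa decomposition. \emph{Math. Ann.}, 378:605--611, 2020. arXiv:1902.09497.

\bibitem{Mon26} N.~Monod. Invariant measures, Gelfand pairs and integral representations. arXiv:2611.14085, 2026.

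\bibitem{Neb} C.~Nebbia. Groups of isometries of a tree and the CCR property. \emph{Rocky Mountain J. Math.}, 29:311--316, 1999.

\bibitem{Sak} S.~Sakai. On a characterization of type~I C*-algebras. \emph{Bull. Amer. Math. Soc.}, 72:508--512, 1966.

\bibitem{Sha} Y.~Shalom. Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group. \emph{Ann. of Math.}, 152:113--182, 2000.

\bibitem{WY} H.~Wendt and M.~Yamashita. Boundaries of groups with compact-by-amenable decomposition. arXiv:2611.24299, 2026.

\end{thebibliography}

\end{document}
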